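\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\tfrac12}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\bf A Katona Theorem for Families with Bounds on\\ Both Intersections and Unions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n,t,s$ be positive integers with $n\gs t+s$. Denote by $N(n,t,s)$ the largest size of a family of subsets of $\{1,\ldots,n\}$ in which any two members have at least $t$ common elements and at least $s$ common non-elements. Denote by $K(n,t)$ the largest size, determined by Katona, when only the first condition is imposed. Frankl, and Bang, Sharp and Winkler, conjectured that $N(n,t,s)=\max_qK(q,t)K(n-q,s)$. We first establish several inequalities which compare binomial weights at opposite levels. We then project the family to a weighted problem on a smaller ground set, and apply these inequalities to complementary pairs of sets. This proves the conjecture for all $n$, $t$ and $s$. The cases $t=s=1$ and $s=1$ are the intersection--union theorem and a theorem of Frankl, respectively.
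\end{abstract}

\section{Introduction}

\subsection{Notations}

Denote $[n]:=\{1,\ldots,n\}$. For $i\notin Y$ we write $Y+i$ for $Y\cup\{i\}$, and $Y^c$ is the complement of $Y$ in the ground set under discussion. The symbol $\E_Y$ denotes the average over all subsets $Y$ of that ground set. A \emph{\textbf{half-integer}} is an element of $\BZ+\h$.

A family $\sF\subseteq2^{[n]}$ is \emph{\textbf{$t$-intersecting}} if $|A\cap B|\gs t$ for all $A,B\in\sF$. It is a \emph{\textbf{$(t,s)$-family}} if
\[|A\cap B|\gs t\quad\text{and}\quad|A\cup B|\ls n-s\qquad\text{for all }A,B\in\sF.\]
Let $K(n,t)$ and $N(n,t,s)$ be the largest sizes of a $t$-intersecting family and of a $(t,s)$-family in $2^{[n]}$.

\subsection{Background}

\subsubsection{One condition}

Erd\H{o}s, Ko and Rado \cite{EKR} asked for the value of $K(n,t)$, and Katona found it.

\begin{thm}[Katona \cite{Ka}]\label{katona}
Let $n\gs t\gs1$. If $n-t$ is even, then $K(n,t)=\sum_{i\ls(n-t)/2}\binom ni$. If $n-t$ is odd, then $K(n,t)=2K(n-1,t)$.
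\end{thm}

The corresponding problem for uniform families was solved by Ahlswede and Khachatrian \cite{AK97}, who later gave a second proof by their pushing--pulling method \cite{AK99}.

\subsubsection{Two conditions}

The equality $N(n,1,1)=2^{n-2}$ is known as the intersection--union theorem. It was proved by several authors, among them Seymour \cite{Se} and Daykin and Lov\'asz \cite{DL}. Frankl extended it as follows, confirming a conjecture of Katona.

\begin{thm}[Frankl \cite{Fr75}]\label{frankl}
If $n>t\gs1$, then $N(n,t,1)=K(n-1,t)$.
\end{thm}

There is a natural construction for general $t$ and $s$. Take a largest $t$-intersecting family on the first $q$ elements and the complements of a largest $s$-intersecting family on the other $n-q$ elements, and form all unions of one set from each. The result is a $(t,s)$-family. The following conjecture is due to Frankl and to Bang, Sharp and Winkler \cite{BSW}; see \cite{FK}.

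\begin{conj}\label{conj}
For some $q$, this construction is a largest $(t,s)$-family.
\end{conj}

Kleitman's correlation inequality \cite{Kl} gives $N(n,t,s)\ls2^{-n}K(n,t)K(n,s)$. This bound lets each condition use the whole ground set, and it is not sharp in general. Frankl and Kupavskii \cite{FK} obtained an almost complete answer to the analogous question over alphabets with at least three letters, and recorded the binary case as a long-standing open problem. We know of no pair $t,s\gs2$ for which Conjecture \ref{conj} had been proved for all large $n$.

\subsection{Main result}

We prove Conjecture \ref{conj} in full.

\begin{thm}\label{main}
Let $n,t,s$ be positive integers with $n\gs t+s$. Then
\[N(n,t,s)=\max_{t\ls q\ls n-s}K(q,t)\,K(n-q,s).\]
\end{thm}

Our starting point is the method by which Liao, Lv, Cao and Lu \cite{LLCL} proved an Erd\H{o}s--Ko--Rado theorem for bounded multisets. They project the family to a weighted set system and complete it to a maximal intersecting family, which contains one set from each complementary pair. They then compare the weights of complementary sets by unimodality. We project to the elements lying between an initial block of size $a$ and a final block of size $b$, so that the weights are products of two binomial tails. The role of maximal intersecting families is played by functions which change sign under complementation. By comparing complementary sets, we show that one of the two blocks can always absorb two more elements without loss.

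\begin{rem}
{\em The rounding operation in Lemma \ref{round} is a reformulation of the exchanges in the generating set and pushing--pulling methods of Ahlswede and Khachatrian \cite{AK97,AK99}. Shifting and the lattice path criterion in Lemma \ref{start} are standard; see Frankl \cite{Fr87}. What is new here is that the two exchanges are performed together, with probabilities for which the gain from one pays for the loss from the other.}
\end{rem}

Section \ref{pre} contains the inequalities for binomial tails. Theorem \ref{main} is proved in Section \ref{proof}.

\section{Preliminaries}\label{pre}

Fix positive integers $t$ and $s$. For $k\gs1$ denote
\[F_k(x):=2^{-k}\sum_{i\ls(k-t)/2+x}\binom ki,\qquad G_k(x):=2^{-k}\sum_{i\ls(k-s)/2+x}\binom ki.\]
We use these only when the upper limit of summation is an integer. Denote
\[D_k(x):=F_k(x+\h)-F_k(x-\h),\qquad \psi(k,r):=\binom kr\Big/\sum_{i\ls r}\binom ki\quad(0\ls r\ls k).\]

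\begin{lem}\label{easy}
The following statements hold, and {\rm(i)} and {\rm(ii)} also hold for $G_k$.
\begin{itemize}
\item[\rm(i)] $F_{k+1}(x)=\h\big(F_k(x-\h)+F_k(x+\h)\big)$.
\item[\rm(ii)] $D_k(x)\gs D_k(-x)$ for $x\gs0$. Hence $F_k(x)+F_k(-x)$ is non-decreasing for $x\gs0$.
\item[\rm(iii)] $\psi(k,r)$ is non-increasing in $r$ and non-decreasing in $k$.
\end{itemize}
\end{lem}

\begin{proof}
(i) is Pascal's rule. We have $D_k(x)=2^{-k}\binom k{(k-t+1)/2+x}$ and $(k-t+1)/2\ls k/2$, so (ii) follows from the symmetry and unimodality of the binomial coefficients. For (iii), write $1/\psi(k,r)=\sum_{i=0}^r\prod_{j=0}^{i-1}\frac{r-j}{k-r+j+1}$.
\end{proof}

For the rest of this section, let $a\gs t$ and $b\gs s$ be such that $a-t$ and $b-s$ are even. Write $G:=G_b$ and
\[\alpha:=\frac{F_{a+2}(0)}{F_a(0)}-1,\qquad\beta:=\frac{G_{b+2}(0)}{G(0)}-1,\qquad\rho:=\frac{F_a(1)}{F_a(0)},\]
\[\theta:=\frac{s-1}{b+1},\qquad\lambda:=\frac{1+\theta}{1-\theta}.\]
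\emph{We assume that $\alpha\gs\beta$.} Put $r_0=(a-t)/2$. By Lemma \ref{easy} (i), we have $4\alpha F_a(0)=D_a(\h)-D_a(-\h)$. Hence
\begin{equation}\label{alpha}
\alpha=\frac{(t-1)\psi(a,r_0)}{4(r_0+1)}\gs0,
\end{equation}
and the same formula holds for $\beta$ with $b,s$ in place of $a,t$.

\begin{lem}\label{ratio}
We have $\rho\gs\lambda$, $\rho\gs1+4\alpha$ and $\beta/(1+\beta)\gs\theta^2$. Moreover,
\[F_k(x)\gs\rho F_k(x-1)\qquad\text{for }k\gs a\text{ and }x\ls1-\h(k-a).\]
\end{lem}

\begin{proof}
Let $\Lambda=\binom a{r_0+1}/\binom a{r_0}\gs1$. Then $4\alpha=(\rho-1)(1-1/\Lambda)\ls\rho-1$. Since $\binom a{i+1}\gs\Lambda\binom ai$ for $i\ls r_0$, we have $\rho\gs\Lambda$. For $b$ and $s$ the number corresponding to $\Lambda$ is $\lambda$. Therefore
\[(\rho-1)(1-1/\rho)\gs4\alpha\gs4\beta\gs(\lambda-1)(1-1/\lambda)=\frac{4\theta^2}{1-\theta^2},\]
which gives $\rho\gs\lambda$ and the bound for $\beta$. For $k=a$, the last statement follows from Lemma \ref{easy} (iii), because $F_a(x-1)=(1-\psi(a,r_0+x))F_a(x)$ when $-r_0\ls x\ls1$. Lemma \ref{easy} (i) extends it to larger $k$.
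\end{proof}

Let $\pi_k(x)$ be the point of $[0,1]$ nearest to $\h+\frac x{k+1}$, so that $\pi_k(x)+\pi_k(-x)=1$. Define
\[\Gamma_k(x):=\pi_k(x)F_{k+1}(x+\h)+(1-\pi_k(x))F_{k+1}(x-\h)-F_k(x).\]

\begin{lem}\label{gain}
If $a\ls k\ls a+2$ and $x>0$, then $\Gamma_k(x)\gs\Gamma_k(-x)\gs\alpha F_k(-x)$.
\end{lem}

\begin{proof}
If $x>(k+1)/2$, then $\Gamma_k(x)\gs0=\Gamma_k(-x)=F_k(-x)$. For $|x|\ls(k+1)/2$, we use
\[F_k(x)-F_{k+1}(x-\h)=\frac{(k-t)/2+x+1}{k+1}\,D_{k+1}(x)\]
to obtain $\Gamma_k(x)=\frac{t-1}{2(k+1)}D_{k+1}(x)$. So the first inequality follows from Lemma \ref{easy} (ii). Now let $r=(k-t)/2-x$. As $r$ is an integer less than $r_0+1$, we have $r\ls r_0$. If $r<0$, then $F_k(-x)=0$. Otherwise $\Gamma_k(-x)/F_k(-x)=\frac{(t-1)\psi(k,r)}{4(r+1)}\gs\alpha$ by (\ref{alpha}) and Lemma \ref{easy} (iii).
\end{proof}

For an integer $y$, denote
\[q_+:=G(y+1)-G(y),\quad q_-:=G(y)-G(y-1),\quad S:=q_++q_-,\quad\xi:=\frac{1-\theta}2+\frac y{b+1}.\]
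A prime indicates the same quantity at $-y$. With $r=(b-s)/2+y$, we have $S=2^{-b}\binom{b+1}{r+1}$ and $\xi=\frac{r+1}{b+1}$. Thus
\begin{equation}\label{q}
q_-=\xi S,\qquad q_+=(1-\xi)S,\qquad\xi+\xi'=1-\theta,\qquad y(S-S')\gs0.
\end{equation}
Also, $\frac{\theta S}{4G(y)}=\frac{(s-1)\psi(b,r)}{4(r+1)}$ for $0\ls r\ls b$. By (\ref{alpha}) and Lemma \ref{easy} (iii),
\begin{equation}\label{beta}
\theta S\ls4\beta G(y)\quad\text{for }y\gs0,\text{ with equality at }y=0.
\end{equation}

\begin{lem}\label{pair}
For a half-integer $x$, let $d(x):=G(x+\h)-G(x-\h)$. Then
\[\frac\beta{1+\beta}\big(G_{b+1}(x)+G_{b+1}(-x)\big)\gs\frac\theta2\big(d(x)+d(-x)\big).\]
\end{lem}

\begin{proof}
Let $L(x)$ be the left side minus the right side, so that $L(-x)=L(x)$. By (\ref{beta}), $L(\h)=0$. For an integer $y\gs1$, (\ref{q}) gives
\[L(y+\h)-L(y-\h)=\frac12\Big(\frac\beta{1+\beta}-\theta^2\Big)(S-S')+\frac{\theta y}{b+1}(S+S').\]
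This is non-negative by Lemma \ref{ratio}.
\end{proof}

Define $\eta(y):=0$ if $\xi<0$, $\eta(y):=\xi/(1-\xi)$ if $0\ls\xi<\h$, and $\eta(y):=1$ if $\xi\gs\h$. This is a non-decreasing function of $y$. For a real number $\eta$, put
\[H(\eta):=q_--\eta q_++\eta q_-'-q_+'+\theta(S+S').\]

\begin{lem}\label{tilt}
Let $y$ be an integer and $\eta=\eta(y)$. Then $H(1)\gs0$, $q_-\gs\eta q_+$, and
\[-H(\eta)\ls\min\Big\{4\beta\eta\,G(-y),\ \frac{2\theta}\lambda\,q_+'\Big\}.\]
\end{lem}

\begin{proof}
By (\ref{q}), $H(1)=\frac{2y}{b+1}(S-S')\gs0$ and $q_-\gs\eta q_+$. This settles the case $\xi\gs\h$. If $\xi<0$, then $S=0$ and $H(0)=-\xi S'\gs0$.

Suppose $0\ls\xi<\h$. Then $q_-=\eta q_+$ and $q_+'-\eta q_-'=\theta(1+\eta)S'$, so $H(\eta)=\theta(S-\eta S')$. This is non-negative if $y\gs0$. If $y<0$, we use $-H(\eta)\ls\theta\eta S'$, and the first bound follows from (\ref{beta}). In this case $\xi<(1-\theta)/2$, so
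\[\eta\ls\frac{2\xi}{1+\theta}\ls\frac{2(1-\theta)(\xi+\theta)}{1+\theta}=\frac{2(\xi+\theta)}\lambda.\]
Since $q_+'=(\xi+\theta)S'$, the second bound follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $Z$ be a finite set of integers. A function $f$ on $2^Z$ is \emph{\textbf{odd}} if $f(Y^c)=-f(Y)$ for all $Y$. It is \emph{\textbf{shifted}} if $f(Y+i)\gs f(Y+j)$ whenever $i<j$ and $i,j\notin Y$. A \emph{\textbf{profile}} on $Z$ is an odd function $h$ with $h(Y+i)-h(Y)\in\{0,1\}$ for all $Y$ and $i\notin Y$. Its values are all integers or all half-integers. For example, a profile with values $\pm\h$ is the same thing as a maximal intersecting family.

Let $p=\min Z$. For $Y\subseteq Z\setminus\{p\}$, denote $\bar f(Y):=\h(f(Y)+f(Y+p))$. Given a profile $h$, we call such a set $Y$ \emph{\textbf{flat}} of height $x$ if $h(Y)=h(Y+p)=x$. If no set is flat, then $\bar h$ is a profile on $Z\setminus\{p\}$.

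For $i<j$, \emph{\textbf{sorting}} a function means exchanging its values at $Y+i$ and $Y+j$, for every $Y$ avoiding $i$ and $j$ at which the first value is smaller.

\begin{lem}\label{sort}
Finitely many sortings turn a profile $h$ into a shifted profile. No sorting increases the number of flat sets. If $w$ is shifted and $\Psi(x,j)$ is non-decreasing in $x$, then no sorting decreases $\E_Y\,w(Y)\Psi(h(Y),|Y|)$.
\end{lem}

\begin{proof}
Taking maxima and minima preserves the condition on increments, and complementation interchanges the two. So sorting preserves profiles. Each effective sorting decreases $\sum_Yh(Y)\sum_{i\in Y}i$, so the process stops. The last statement is the rearrangement inequality for two terms. Applied with $\Psi(x,j)=x$ and $w(Y)=\pm1$ according as $p\in Y$ or not, it gives the statement on flat sets.
\end{proof}

To \emph{\textbf{raise}} a flat set $Y$ is to increase $h(Y+p)$ by $1$, and to \emph{\textbf{lower}} it is to decrease $h(Y)$ by $1$. These operations change $\bar h(Y)$ by $\h$ and $-\h$, respectively.

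\begin{lem}\label{round}
Let $h$ be a shifted profile, and let $\sigma$ be an odd function from its flat sets to $\{-1,0,1\}$. Suppose that $\sigma(Y)\ls\sigma(Y+i)$ whenever $Y$ and $Y+i$ are flat of the same height. Raise the sets with $\sigma=1$ and lower those with $\sigma=-1$. The result is a profile. It is shifted if $\sigma$ depends only on the height.
\end{lem}

\begin{proof}
Let $Y$ and $Y+i$ avoid $p$, and put $x=h(Y+p)$. As $h$ is shifted, $h(Y+i)\ls x\ls h(Y+i+p)$. Hence
\begin{equation}\label{window}
x-\h\ls\bar h(Y)\ls\bar h(Y+i)\ls x+\h.
\end{equation}
Thus the pairs $(h(X),h(X+p))$ for $X=Y$ and $X=Y+i$ occur, in this order and possibly coinciding, in the list $(x-1,x)$, $(x,x)$, $(x,x+1)$. By the hypothesis on $\sigma$, this remains true afterwards. So the increments are still $0$ or $1$, and $h(Y+i)\ls h(Y+p)$ still holds. Oddness is clearly preserved. If $\sigma$ depends only on the height, then both entries of the new pair are non-decreasing functions of the old value of $\bar h$. This gives the remaining inequalities for shiftedness.
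\end{proof}

We use two random choices of $\sigma$ which depend only on the height and vanish at height $0$. In the \emph{\textbf{fair rounding}}, $\sigma$ is the sign of the height multiplied by one uniformly random sign. In the \emph{\textbf{$k$-rounding}}, we take $\omega$ uniformly from $[0,1]$. At a height $x>0$ we put $\sigma=1$ if $\omega\ls\pi_k(x)$ and $\sigma=-1$ otherwise, and at height $-x$ we use the opposite value. For a flat set $Y$ of height $x\ne0$, the $k$-rounding increases the average of $F_k\circ h$ over $Y$ and $Y+p$ by $\Gamma_k(x)$ in expectation.

Call a shifted integer profile \emph{\textbf{tight}} if all its flat sets have height $0$.

\begin{lem}\label{two}
Let $u$ be a tight profile whose two smallest ground elements are $p<p'$. For $Y$ avoiding both, let $\nu(Y)=\h(\bar u(Y)+\bar u(Y+p'))$. Then $(\bar u(Y),\bar u(Y+p'))$ is one of
\[(x-\h,x+\h)\ \ (x\in\BZ),\qquad(x,x)\ \ (x\in\BZ+\h),\qquad(0,0),\qquad(0,\h),\qquad(-\h,0).\]
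Let $R$ be an odd non-decreasing map on $\h\BZ\cup\{\pm\frac14\}$ which fixes the integers and satisfies $R(\frac14)\ls\h$. Then $R\circ\nu$ is odd and shifted, and its increments lie in $[0,1]$.
\end{lem}

\begin{proof}
The list follows from (\ref{window}). It only remains to show $R(\nu(Y+i))-R(\nu(Y))\ls1$. The increments of $\nu$ lie in $[0,1]$, so this is clear if one of the two values of $\nu$ is an integer. It is also clear if both are $\pm\frac14$. If $\nu(Y)=x$ is a half-integer, then $\bar u(Y+i)\ls\bar u(Y+p')=x$. So both values lie in $[x-\h,x+\h]$, and so do their images. The case where $\nu(Y+i)$ is a half-integer follows by complementation.
\end{proof}

We now introduce the weighted problem. Let $a\gs t$ and $b\gs s$, with $a-t$ and $b-s$ even and $z:=n-a-b\gs0$. Let $|Z|=z$, and define
\[M(a,b):=\max_{u,v}\ \E_Y\,F_a(u(Y))\,G_b(-v(Y)),\]
where $u$ and $v$ range over the integer profiles on $Z$. Replacing $Y$ by $Y^c$ shows that this problem is symmetric in $(a,t)$ and $(b,s)$.

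\begin{lem}\label{start}
$N(n,t,s)\ls2^nM(t,s)$.
\end{lem}

\begin{proof}
Let $\sF$ be a largest $(t,s)$-family. Shifting preserves the $t$-intersecting property \cite{EKR,Fr87}, and it acts on the complements as a shift in the opposite direction. So we may assume that $\sF$ is closed under replacing an element of a member by a smaller non-element.

For $A,B\in\sF$, let $P_j=|A\cap[j]|+|B\cap[j]|-j$ for $0\ls j\ls n$. We claim that $\max_jP_j\gs t$. Otherwise, take a counterexample for which the sum of the elements of $A$ is smallest, and let $\ell$ be the $t$-th element of $A\cap B$. Since $P_\ell<t$, there is a largest $i<\ell$ outside $A\cup B$. We have $P_j\ls P_\ell-1$ for $i\ls j<\ell$. So replacing $\ell$ by $i$ in $A$ gives a smaller counterexample, a contradiction.

The same argument for the complements, read from right to left, gives $\max_jP_j-P_n\gs s$. Hence the maximum is attained at some $j$ with $t\ls j\ls n-s$. With $Z=\{t+1,\ldots,n-s\}$, we get $P_t+|A\cap B\cap Z|\gs t$, that is,
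\begin{equation}\label{walk}
|A\cap[t]|+|B\cap[t]|+|A\cap B\cap Z|\gs2t.
\end{equation}
For $Y\subseteq Z$, define
\[u_0(Y):=\max_{A\in\sF}\big(t-|A\cap[t]|-|(A\cap Z)\setminus Y|\big).\]
Its increments are $0$ or $1$, and $u_0(Y)+u_0(Y^c)\ls0$ by (\ref{walk}). Let $u(Y)$ be the median of $u_0(Y)$, $0$ and $-u_0(Y^c)$. Then $u$ is an integer profile and $u\gs u_0$. Thus a member $A$ with $A\cap Z=Y$ omits at most $u(Y)$ elements of $[t]$. Symmetrically, there is an integer profile $v$ such that every such $A$ contains at most $v(Y^c)=-v(Y)$ of the last $s$ elements. Therefore at most $2^{t+s}F_t(u(Y))G_s(-v(Y))$ members have trace $Y$ on $Z$.
\end{proof}

The main step is the following.

\begin{prop}\label{step}
If $z\gs2$ and $\alpha\gs\beta$, then $M(a,b)\ls M(a+2,b)$.
\end{prop}

We prove it in three lemmas. For a profile $h$ on a set $V$ with values in $|V|/2+\BZ$, denote
\[g_h(Y):=G\big(h(Y)-|Y|+|V|/2\big).\]
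This function is non-increasing under inclusion, and it is shifted if $h$ is. Substituting $h(Y)=|Y|-z/2-v(Y)$, we get
\[M(a,b)=\max_{u,h}\ \E_Y\,F_a(u(Y))\,g_h(Y).\]
Sorting $u$ and $h$ simultaneously does not decrease this average. So some optimal pair consists of shifted profiles.

Let $p=\min V$. If $Y$ is not flat for $h$, then $g_h(Y)=g_h(Y+p)$. If it is flat, then raising it makes both values equal to the larger one, and lowering it makes both equal to the smaller one. When no set is flat, $g_h$ does not depend on $p$ and can be identified with $g_{\bar h}$. We record a consequence.

\begin{itemize}
\item[$(*)$] Let $h$ be a shifted half-integer profile, and suppose $w(Y+p)\gs w(Y)$ for all $Y$. Then some outcome $h'$ of the fair rounding satisfies $\E_Y\,wg_{h'}\gs\E_Y\,wg_h$. This $h'$ is shifted and has no flat set.
\end{itemize}
Indeed, the expectation of $\E_Y\,wg_{h'}$ is $\E_Y\,\bar w\,\overline{g_h}$. This is at least $\E_Y\,wg_h$, because $w$ and $g_h$ are monotone in $p$ in opposite directions.

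If $z$ is even, let $m$ be the first element of $Z$ and put $k=a$. If $z$ is odd, let $m$ be the second element of $Z$ and put $k=a+1$. In both cases, let $W=\{i\in Z:i>m\}$ and $c=\min W$. Define
\[\Phi(0):=F_{a+2}(0),\qquad\Phi(x):=F_{k+1}(x)\quad\text{for }0\ne x\in\h(k+1-a)+\BZ.\]
The function $\Phi$ is non-decreasing. By Lemma \ref{easy} (i) and (ii),
\begin{equation}\label{even}
\Phi(x)+\Phi(-x)\gs2\Phi(0).
\end{equation}

Given an integer profile $h$ on $W+m$ and a set $X\subseteq W$, write $\bar g(X):=\h(g_h(X)+g_h(X+m))$ and $q(X):=g_h(X)-g_h(X+m)$. Call $X$ \emph{\textbf{critical}} if it is flat of height $0$, and let $\chi$ be the indicator function of the critical sets. If $X$ is critical, then so is $X^c$, and
\begin{equation}\label{crit}
\bar g(X)=G_{b+1}(x),\qquad q(X)=d(x),\qquad\text{where }x=|W|/2-|X|.
\end{equation}

The first lemma moves $m$ to the left block. It also sets aside a surplus at each critical set.

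\begin{lem}\label{first}
There are a shifted integer profile $h$ on $W+m$ and a function $\mu$ on $2^W$ such that
\begin{equation}\label{surplus}
M(a,b)\ls\E_X\Big[\Phi(\mu(X))\,\bar g(X)-\frac\theta2\,\Phi(-|\mu(X)|)\,q(X)\chi(X)\Big].
\end{equation}
If $z$ is odd, $\mu$ is a shifted integer profile. If $z$ is even, $\mu=\bar u$ for a tight profile $u$ on $Z$.
\end{lem}

\begin{proof}
We first find $h$, a random $\mu$ of the stated form, and functions $e_0,e_1$ on $2^W$ with
\begin{equation}\label{e}
M(a,b)\ls\E_X\,\h\big(e_0(X)g_h(X)+e_1(X)g_h(X+m)\big).
\end{equation}
Each $X$ will be of one of the following kinds, and $X^c$ will be of the same kind with $-x$ in place of $x$.
\begin{itemize}
\item[(a)] $e_0=F_k(x-\h)$, $e_1=F_k(x+\h)$ and $\mu=x$.
\item[(b)] $e_0=e_1=F_k(x)$ with $x\ne0$. Here $\mu=x+\h$ with probability $\pi_k(x)$, and $\mu=x-\h$ otherwise.
\item[(c)] $e_0=e_1=F_a(0)$ and $\mu=0$.
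\end{itemize}

\emph{Case 1. $z$ is even.} Take an optimal pair $(u_0,h)$ of shifted profiles. Let $e_0(X)=F_a(u_0(X))$ and $e_1(X)=F_a(u_0(X+m))$. Let $u$ be the $a$-rounding of $u_0$, and put $\mu=\bar u$.

\emph{Case 2. $z$ is odd.} Let $p=\min Z$. By $(*)$, there is an optimal pair whose second profile $h_0$ is shifted and has no flat set. Put $h=\bar h_0$. Among the profiles $u$ for which $(u,h_0)$ is optimal, choose one with the fewest flat sets. By Lemma \ref{sort}, we may take it to be shifted. Since $g_{h_0}$ does not depend on $p$, Lemma \ref{gain} shows that the $a$-rounding of $u$ does not decrease the objective in expectation. So $u$ is tight.

Let $\nu$ be as in Lemma \ref{two}, and give a flat set $X$ or $X+m$ of $u$ the sign $\sigma=\sgn\nu(X)$. Let $u^+$ and $u^-$ be the functions obtained from $u$ by raising and lowering according to $\sigma$ and $-\sigma$, respectively. At a flat set with $\sigma\ne0$, the average of $F_a\circ u^{\pm}$ over $p$ and over the two signs is $F_{a+2}(0)\gs F_a(0)$. So the mean of the objective at $u^+$ and at $u^-$ is at least $M(a,b)$. By Lemma \ref{round}, $u^+$ is a profile, and its objective is at most $M(a,b)$. Hence the objective at $u^-$ is at least $M(a,b)$, although $u^-$ need not be a profile.

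Let $e_0(X)$ and $e_1(X)$ be the averages over $p$ of $F_a\circ u^-$ at $X$ and at $X+m$. Then (\ref{e}) holds. In passing from $u$ to $u^-$, the last two pairs listed in Lemma \ref{two} both become $(-\h,\h)$. Put $\mu=R\circ\nu$, where $R(\pm\frac14)=0$ and $R$ moves each half-integer by $\pm\h$ as in the $(a+1)$-rounding. By Lemma \ref{two}, $\mu$ is a shifted integer profile, and every $X$ is of kind (a), (b) or (c).

\medskip
In both cases, the term in (\ref{e}) equals $\bar e\bar g-\frac14(e_1-e_0)q$, where $\bar e=\h(e_0+e_1)$. Also, the expectation of $\Phi(\mu(X))$ is at least $\bar e(X)$. So a non-critical set contributes at least as much to (\ref{surplus}), in expectation, as to (\ref{e}). For a critical set $X$, we compare the total contributions of $X$ and $X^c$.

In kind (a), Lemmas \ref{easy} (ii) and \ref{ratio} show that at both sets
\[e_1-e_0\gs D_k(-|x|)\gs2\,\frac{\lambda-1}{\lambda+1}\,F_{k+1}(-|x|)=2\theta\,\Phi(-|\mu|),\]
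which suffices. In kinds (b) and (c), let $f$ be the expectation of $\Phi(-|\mu(X)|)$. At both sets, the expectation of $\Phi(\mu)-\bar e$ is at least $\frac\alpha{1+\alpha}f$. This follows from Lemma \ref{gain} in kind (b), and from the definition of $\alpha$ in kind (c). By $\alpha\gs\beta$, (\ref{crit}) and Lemma \ref{pair},
\[\frac\alpha{1+\alpha}\,f\,\big(\bar g(X)+\bar g(X^c)\big)\gs\frac\theta2\,f\,\big(q(X)+q(X^c)\big).\]
Thus (\ref{surplus}) holds in expectation, and hence for some outcome $\mu$.
\end{proof}

Fix such $h$ and $\mu$. The function $\mu$ is odd, shifted and non-decreasing. For $Y\subseteq W\setminus\{c\}$, define $w(Y):=\Phi(\mu(Y))$ and
\[w(Y+c):=\begin{cases}(1+2\alpha)\,\Phi(\mu(Y+c))&\text{if }\mu(Y)=\mu(Y+c)<0,\\ \Phi(\mu(Y+c))&\text{otherwise.}\end{cases}\]
By Lemma \ref{ratio}, we have $\Phi(x')\gs\h(1+\rho)\Phi(x)\gs(1+2\alpha)\Phi(x)$ whenever $x<0$ and $x'>x$. So $w(Y+c)$ is a non-decreasing function of the pair $(\mu(Y),\mu(Y+c))$. It follows that $w$ is shifted, and clearly $w(Y+c)\gs w(Y)$.

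The second lemma spends the surplus to free the second factor from $m$ and $c$.

\begin{lem}\label{second}
There is a shifted half-integer profile $h_2$ on $W$, without flat sets, such that $M(a,b)\ls\E_X\,w(X)g_{h_2}(X)$.
\end{lem}

\begin{proof}
For $Y\subseteq W\setminus\{c\}$, put $y=y(Y):=(|W|-1)/2-|Y|$, which is an integer. Take $\omega$ uniformly from $[0,1]$. Let $\tau_0(Y)=1$ if $\mu(Y)>0$ and $\omega>\eta(y(Y))$. Let $\tau_0(Y)=-1$ if $Y^c$ satisfies these two conditions, and let $\tau_0(Y)=0$ otherwise. As $\mu(Y^c)=-\mu(Y+c)$, the function $\tau_0$ is well defined, odd and non-decreasing.

Define $\tau$ by tossing a fair coin. On heads, let $\tau\equiv0$. On tails, let $\tau(Y)$ be the sign of $\bar h(Y)+\bar h(Y+c)$ if this is non-zero, and $\tau_0(Y)$ otherwise. Then $\tau$ is also odd and non-decreasing. For a critical set $X$ with $X\setminus\{c\}=Y$, put
\[\sigma(X):=\begin{cases}\tau(Y)&\text{if }\tau(Y)\ne0,\\ 1&\text{if }\tau(Y)=0\text{ and }c\in X,\\ -1&\text{if }\tau(Y)=0\text{ and }c\notin X.\end{cases}\]
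On the other flat sets of $h$, use the fair rounding. By Lemma \ref{round}, we obtain a random profile $h'$ without flat sets. Let $h_1=\overline{h'}$, a half-integer profile on $W$.

We claim that the expectation of $\E_X\,wg_{h_1}$ is at least the right side of (\ref{surplus}). Suppose first that $Y$ and $Y+c$ are not both critical. Then each of them that is flat is raised with probability exactly $\h$. So $g_{h_1}$ has expectation $\bar g$ at both sets, and it is enough to use $w\gs\Phi\circ\mu$.

Now suppose that $Y$ and $Y+c$ are both critical. Then so are $Y^c$ and $Y^c+c$. Use the notation of Section \ref{pre} at $y=y(Y)$, and write
\[f_0=\Phi(\mu(Y)),\quad f_1=\Phi(\mu(Y+c)),\quad f_0'=\Phi(-\mu(Y+c)),\quad f_1'=\Phi(-\mu(Y)).\]
By (\ref{crit}),
\[\bar g(Y)=G(y)+\h q_+,\quad q(Y)=q_+,\quad\bar g(Y+c)=G(y)-\h q_-,\quad q(Y+c)=q_-.\]
The function $g_{h_1}$ equals $G(y)$ at both $Y$ and $Y+c$, with two exceptions. It equals $G(y)+q_+$ at $Y$ if $\tau(Y)=1$, and $G(y)-q_-$ at $Y+c$ if $\tau(Y)=-1$. The same holds for $Y^c$ with primes.

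Let $\Delta$ be twice the sum, over these four sets, of the expectation of $wg_{h_1}$ minus the term in (\ref{surplus}). We show that $\Delta\gs0$. After interchanging $Y$ and $Y^c$ if necessary, there are two cases.

\emph{Case 1. $\mu(Y)\ls0\ls\mu(Y+c)$.} Here $\tau(Y)=0$, and $w=\Phi\circ\mu$ at all four sets. Thus
\[\Delta=(f_1+\theta f_0')q_-+(f_1'+\theta f_0)q_-'-(1-\theta)(f_0q_++f_0'q_+').\]
We have $f_0,f_0'\ls\Phi(0)\ls f_1,f_1'$. By (\ref{even}), the first two coefficients are at least $(1+\theta)\Phi(0)$. Hence $\Delta\gs\Phi(0)H(1)\gs0$ by Lemma \ref{tilt}.

\emph{Case 2. $\mu(Y)>0$.} Let $\eta=\eta(y)$. With probability $\h(1-\eta)$ we have $\tau(Y)=1$ and $\tau(Y^c)=-1$, and otherwise both vanish. Put $\varepsilon=w(Y^c+c)-f_1'$. Then
\begin{align*}
\Delta={}&f_1q_--\eta f_0q_++\theta(f_1'q_++f_0'q_-)\\
&+\eta f_1'q_-'-f_0'q_+'+\theta(f_0'q_+'+f_1'q_-')+\varepsilon\big(2G(-y)-(1-\eta)q_-'\big).
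\end{align*}
We have $f_0\gs f_1'$, and $f_1-f_0\gs f_1'-f_0'$ by Lemma \ref{easy} (ii). Also, $q_-\gs\eta q_+$ and $q_-'\ls G(-y)$. It follows that
\[\Delta\gs f_1'H(\eta)+(1-\theta)(f_1'-f_0')(q_-+q_+')+2\varepsilon\eta\,G(-y).\]
If $\mu(Y+c)=\mu(Y)$, then $\varepsilon=2\alpha f_1'\gs2\beta f_1'$. Otherwise $\mu(Y+c)=\mu(Y)+1$. Then $f_1'\gs\lambda f_0'$ by Lemma \ref{ratio}, and so $(1-\theta)(f_1'-f_0')\gs\frac{2\theta}\lambda f_1'$. In either event, Lemma \ref{tilt} gives $\Delta\gs0$.

\medskip
This proves the claim, so $M(a,b)\ls\E_X\,wg_{h_1}$ for some outcome $h_1$. Since $w$ is shifted, Lemma \ref{sort} allows us to make $h_1$ shifted. Applying $(*)$ now gives $h_2$.
\end{proof}

The third lemma shows that the weight $w$ can be attained.

\begin{lem}\label{third}
$\E_X\,w(X)g_{h_2}(X)\ls M(a+2,b)$.
\end{lem}

\begin{proof}
Since $g_{h_2}$ does not depend on $c$, the left side depends on $w$ only through $\bar w$.

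\emph{Case 1. $z$ is odd.} Let $u'$ be the $(a+2)$-rounding of $\mu$. By Lemma \ref{gain}, the average of $F_{a+2}\circ u'$ over $Y$ and $Y+c$ has expectation at least $\bar w(Y)$. The pair $(u',h_2)$ is admissible for $M(a+2,b)$, because $|W|=z-2$.

\emph{Case 2. $z$ is even.} Here $\mu=\bar u$ with $u$ tight. Let $\nu$ be as in Lemma \ref{two}, and take $\omega$ uniformly from $[0,1]$. Let $R$ fix the integers and move each half-integer by $\pm\h$ as in the $(a+1)$-rounding with this $\omega$. Let $R(\pm\frac14)=\pm\h$ if $\omega\ls\h$, and $R(\pm\frac14)=0$ otherwise. Since $\pi_{a+1}(\h)\gs\h$, the map $R$ is non-decreasing.

For $Y\subseteq W\setminus\{c\}$ with $R(\nu(Y))=x$, let $(u'(Y),u'(Y+c))$ be $(x-\h,x+\h)$ if $x$ is an integer, and $(x,x)$ otherwise. By Lemma \ref{two}, $u'$ is a half-integer profile on $W$. The average of $F_{a+1}\circ u'$ over $Y$ and $Y+c$ has expectation at least $\bar w(Y)$. This follows from Lemma \ref{gain} when $\nu(Y)$ is a half-integer. For the other pairs listed in Lemma \ref{two} there is equality, as $\Phi(0)=F_{a+2}(0)$.

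Fix an outcome with $\E_X\,F_{a+1}(u')g_{h_2}\gs\E_X\,wg_{h_2}$. By Lemma \ref{sort}, we may assume that $u'$ is shifted. By Lemma \ref{gain}, some outcome $u''$ of its $(a+1)$-rounding does not decrease the left side. This profile has no flat set, so
\[\E_X\,F_{a+1}(u'')g_{h_2}=\E_Y\,F_{a+2}(\overline{u''})\,g_{\bar h_2}.\]
The right side is at most $M(a+2,b)$, because $|W\setminus\{c\}|=z-2$.
\end{proof}

Proposition \ref{step} follows from Lemmas \ref{second} and \ref{third}.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} The construction preceding Conjecture \ref{conj} gives the lower bound. For the upper bound, start with $(a,b)=(t,s)$. Suppose $n-a-b\gs2$. If $\alpha\gs\beta$, replace $a$ by $a+2$, and otherwise replace $b$ by $b+2$. By Proposition \ref{step} and the symmetry of $M$, the value $M(a,b)$ does not decrease.

The process ends with $n-a-b\in\{0,1\}$. The only integer profile on a set with at most one element is identically zero. So Lemma \ref{start} and Theorem \ref{katona} give
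\[N(n,t,s)\ls2^nF_a(0)G_b(0)=K(a,t)\,K(n-a,s).\]
Since $t\ls a\ls n-s$, the proof is complete.\qed

\begin{rem}
{\em The proof also finds an optimal $q$. Start from blocks of sizes $t$ and $s$, and repeatedly give two more elements to the block whose Katona bound grows by the larger factor. For example, $N(8,2,2)=K(4,2)^2=25$. We have determined the maximum size only, and have not classified the extremal families. They are not unique in general. For $t=s=1$, every choice of $q$ and of two maximal intersecting families in the construction gives a family of size $2^{n-2}$.}
\end{rem}

\end{document}
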